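\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}\newcommand{\T}{\mathbf T}\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The conformal loop ensemble in lozenge tilings of a hexagon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two independent lozenge tilings of a hexagon, superimposed as dimer configurations, form a collection of loops. We prove that these loops converge as curves to nested $\CLE$ in the complex structure of the liquid region. This holds for hexagons of all proportions, under the uniform measure and under volume-weighted measures. It follows from a general theorem about interlacing particle systems whose transfer matrices are diagonal in bases of orthogonal polynomials.
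\end{abstract}

\section{Introduction}

\textbf{Particle system.} Let $A,B,C$ be integers such that $(A,B,C)/N$ tends to $(\alpha,\beta,\gamma)\in(0,\infty)^3$, and fix $\mu\in\R$. A lozenge tiling of the hexagon with sides $A,B,C,A,B,C$ represents a stack of cubes in a box, and the lozenges of any one type form interlacing particles. Give each tiling a probability proportional to $e^{\mu\mathrm{Vol}/N}$, where $\mathrm{Vol}$ counts the cubes. The case $\mu=0$ is the uniform measure.

A tiling is also a perfect matching of part of the honeycomb graph. Superimpose two independent samples, erase the doubled edges, and rescale by $1/N$. What remains is a collection $\mathcal L_N$ of disjoint simple loops, the \emph{double-dimer loops}. They are the level lines of the difference of the two height functions.

\smallskip
\textbf{Limit shape.} The tiling is frozen outside a \emph{liquid region} $\D$, which carries an explicit diffeomorphism $\Om$ onto the upper half-plane $\HH$. For $\mu=0$, the region $\D$ is the inscribed ellipse \cite{CLP}. In affine coordinates that make it the unit disc,
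\begin{equation}\label{klein}
\Om(x,y)=\frac{x+i\sqrt{1-x^2-y^2}}{1-y}.
\end{equation}
The formulas for general $\mu$ are in Section \ref{specific}. The height fluctuations converge to the pullback by $\Om$ of the Gaussian free field; see \cite{P,Du}, and \cite{H} for general polygons.

\smallskip
\textbf{Loop fluctuations.} Kenyon conjectured that double-dimer loops converge to the nested conformal loop ensemble $\CLE$; see \cite[Section 2.3]{Sch} for the conjecture and \cite{SW} for $\CLE$. We use the usual metric. Two collections are within distance $\eps$ if there is a partial matching between them which covers all loops of diameter greater than $\eps$, and in which matched loops are uniformly $\eps$-close after reparametrization.

\begin{theorem}\label{hexagon}
For all $\alpha,\beta,\gamma>0$ and $\mu\in\R$, the collection $\mathcal L_N$ converges in law in this metric to the preimage under $\Om$ of nested $\CLE$ in $\HH$.
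\end{theorem}

For Temperleyan domains of the square lattice, convergence of the homotopy classes of the loops relative to finitely many punctures is due to Kenyon \cite{K}, Dub\'edat \cite{Db}, Basok and Chelkak \cite{BC}, and Bai and Wan \cite{BW}. Homotopy classes do not detect long thin excursions, so this does not give convergence of curves. That was obtained in 2026 in two square-lattice settings: the Temperleyan half-plane \cite{O} and the biased Aztec diamond \cite{L}. The latter is the closest earlier work. To our knowledge, Theorem \ref{hexagon} is the first convergence of double-dimer curves for lozenge tilings, and the first for volume-weighted measures. No result of \cite{O,L} is used, and we do not claim that our estimates are unrelated to theirs.

\smallskip
\textbf{Idea of proof and generalization.} The starting point is Kuan's proof \cite{Ku} of Gaussian free field fluctuations for interlacing particles, which builds on \cite{K2}. There a determinant is expanded into cycles, and each cycle is summed along half-rows. The sum tends to a multiple contour integral over arcs from $\bar\Om$ to $\Om$, and the cycles of length at least three cancel. We attach a nilpotent $2\times2$ matrix to each half-row. The same integrals appear, but they no longer cancel. They add up to Dub\'edat's tau function, which identifies the homotopy classes.

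To control the curves, we reverse long pieces of loops. A Cauchy--Schwarz inequality shows that the cost of a reversal depends on the number of long pieces and not on $N$. Reversing $k$ pieces creates a flux that has weight $e^{-ck^2}$, which gives tightness. Reversing one side of a thin excursion creates a jump that a free field cannot have, which excludes such excursions.

\begin{theorem}
If a lozenge tiling model is normal in two lattice directions, in the sense of Definition \ref{normal}, then its double-dimer loops converge as curves to nested $\CLE$ in its liquid region.
\end{theorem}

The precise statement is Theorem \ref{main}. Normality is a strong assumption, and general polygons are not covered.

Several ingredients come from elsewhere. The Cauchy--Schwarz step is a form of reflection positivity \cite{FILS}. Reversal of paths to change the flux is familiar from the six-vertex model \cite{DGHMT}. Extracting limits from recurrence matrices follows \cite{BO,Du}. The test for jumps rests on the fact that nonconstant integer-valued functions are not in $H^{1/2}$ \cite{BBM}.

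\smallskip
\textbf{Outline of paper.} Section \ref{statement} gives the assumptions, and Sections \ref{algebra} and \ref{analysis} prove the general theorem. Section \ref{specific} verifies the assumptions for the hexagon. Section \ref{lemmas} contains four lemmas used along the way. Positive constants $c,C$ do not depend on $N$.

\section{General Results}
\subsection{Statement of the Main Theorem}\label{statement}

For each $N$, consider a weighted dimer model on a piece of the honeycomb graph of mesh $1/N$, inside a fixed bounded set. Choose one of the three edge directions. The lines through face centres that cross only edges of this direction are the \emph{rows}, and the edges they cross are the \emph{sites}. Use affine coordinates $(x,s)$ in which the rows are lines $s=\text{const}$, and both rows and sites have spacing $1/N$. The first and last rows tend to $s_{\min}<s_{\max}$. A real number $s$ stands for the nearest row, and functions of faces are extended to the plane by moving to the nearest row.

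A site is \emph{occupied} if it is not a dimer. The occupied sites form $n$ non-intersecting paths. We assume that these start from all sites of the first row and end at all sites of the last row. Sites have weight $1$, so the other edge weights are weights of steps. Let $H_s$ be the $\ell^2$ space of the sites of row $s$, and let $t_s:H_s\to H_{s+1/N}$ be the matrix of step weights.

\begin{definition}\label{normal}
The model is \emph{normal} in the chosen direction if each $H_s$ has an orthonormal basis $u^s_k$, indexed by an integer interval $I_s$ with minimum $-n$, such that the following hold. All limits are locally uniform in $s\in(s_{\min},s_{\max})$.
\begin{enumerate}
\item The vector $u_{-n}^s$ is positive. For a fixed smooth function $\xi$ with $\xi'>0$, multiplication by $\xi(x)$ is a tridiagonal matrix $\Xi_s$ in this basis, with positive off-diagonal entries.
\item For large $N$, the interval $I_s$ contains all $k$ with $|k|\le\sqrt N$. Uniformly in these $k$, the diagonal and off-diagonal entries of $\Xi_s$ tend to smooth functions $b(s)$ and $a(s)>0$.
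\item We have $t_su^s_k=c^s_ku_k^{s+1/N}$, where $c_k^s>0$ on $I_s\cap I_{s+1/N}$ and $c_k^s=0$ for larger $k$. Moreover $c^s_{k+1}\le e^{-c/N}c_k^s$ for all $k$ and $s$.
\item For fixed $k$, $N\log(c_k^s/c_{k+1}^s)\to\tau'(s)$, where $\tau$ is an increasing diffeomorphism of $(s_{\min},s_{\max})$ onto $\R$.
\end{enumerate}
\end{definition}

Let $\D=\{|\xi(x)-b(s)|<2a(s)\}$. On $\D$, define $\theta\in(0,\pi)$ and $\Om$ by
\begin{equation}\label{Omega}
\xi(x)=b(s)+2a(s)\cos\theta,\qquad \Om=e^{\tau(s)+i\theta}.
\end{equation}
Outside $\D$, extend $\theta$ continuously along each row with $\partial_x\theta=-1$. Then $(x,s)\mapsto(\tau,\theta)$ is a homeomorphism onto $\R^2$ that preserves null sets.

\begin{theorem}\label{main}
Suppose the model is normal in two directions, and define $\Om$ using either one. Then its double-dimer loops converge in law, as curves, to $\Om^{-1}(\CLE)$.
\end{theorem}

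We fix some more notation. Let $S^1,S^2$ be the occupied sets of the two samples on a row, and call the sites of $S^1\triangle S^2$ \emph{nodes}. A pair of samples is the same thing as an unoriented superposition together with an orientation of each loop. Loops cross the row upwards at $S^1\setminus S^2$ and downwards at $S^2\setminus S^1$. The height difference is
\[
\varphi(x,s)=\#\{y\in S^1:y>x\}-\#\{y\in S^2:y>x\}.
\]

The space $\bigwedge^{n+f}H_s\otimes\bigwedge^{n-f}H_s$ is the \emph{sector} $f$. It has the orthonormal basis $e_{S^1}\otimes e_{S^2}$. Let $\psi_f$ be the wedge of the $u_k^s$ with $k<f$, and let $\Psi_f=\psi_f\otimes\psi_{-f}$. By condition 1, the entries of $\psi_f$ are positive multiples of Vandermonde determinants, so they are positive.

The minors of products of the $t_s$ count weighted non-intersecting paths. Hence the partition functions of the pair below and above a row, as functions of $(S^1,S^2)$, are both multiples of $\Psi_0$. Let $\T_{s,s'}$ be the matrix of partition functions of pairs in the slab $[s,s']$, normalized so that $\T_{s,s'}\Psi_0=\Psi_0$. Its entries are nonnegative, and it is diagonal in the basis of wedges of the $u_k$.

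The \emph{energy} $E$ of such a basis vector is the sum, over both copies, of $|k+\frac12|$ over the present $k\ge0$ and the absent $k<0$. There are equally many indices of the two kinds. So conditions 3 and 4 show that the corresponding eigenvalue
\begin{equation}\label{gap}
\text{is at most } e^{-c(s'-s)E}\quad\text{and tends to } e^{-(\tau(s')-\tau(s))E}.
\end{equation}
In sector $f$ we have $E\ge f^2$.

\subsection{Algebraic steps in the proof of Theorem \ref{main}}\label{algebra}

Take punctures $z_j=(x_j,s_j)$ with $s_1<\dots<s_m$, and cut from each puncture to the right along its row. Let $U_j$ be nilpotent $2\times2$ matrices. Transport a vector of $\C^2$ along a loop by applying $1+U_j$ at each upward crossing of the $j$th cut, and its inverse at each downward crossing. Denote the monodromy by $\rho(\ell)$, and set
\[
Z_N=\E\prod_{\ell}\tfrac12\tr\rho(\ell).
\]
This is Kenyon's observable \cite{K}. Let $\Pi_j$ be the projection onto the sites of the $j$th cut. For $i\ne j$, let $d_k$ be the product of $c_k^s/c_{-1}^s$ over the steps between $s_i$ and $s_j$. Let $K_{ij}:H_{s_j}\to H_{s_i}$ be diagonal in $k$, with entries $-d_k\mathbf 1_{k\ge0}$ if $i>j$ and $d_k^{-1}\mathbf 1_{k<0}$ if $i<j$.

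\begin{proposition}\label{determinant}
We have $Z_N=\det\big(1+[\mathbf 1_{i\ne j}\,U_i\otimes\Pi_iK_{ij}]_{i,j}\big)$.
\end{proposition}

\begin{proof}
Identify $e_{S^1}\otimes e_{S^2}$ with $e_{S^1}\wedge e_{S^2}\in\bigwedge^{2n}(\C^2\otimes H_s)$, and reorder the factors by position. Each node then carries a vector of $\C^2$. Moving a node from $S^1$ to $S^2$ multiplies the reordering sign by $(-1)^{|S^1|-1+\nu}$, where $\nu$ counts the nodes to its left.

Fix the unoriented superposition in a slab. By planarity, $\nu$ has opposite parities at the two ends of an arc that returns to the same row. It has equal parities at the two ends of an arc that crosses the slab. So, up to one overall sign, the sum over orientations is a tensor product of identities for the crossing arcs and antisymmetric tensors for the returning arcs.

The operator $G_j=\bigwedge(1+U_j\otimes\Pi_j)$ applies $1+U_j$ at the nodes of the cut and acts trivially at doubly occupied sites. Contracting, each superposition contributes its weight times $\pm\prod\tr\rho(\ell)$. The sign does not depend on $\rho$, and it is $+$ for trivial $\rho$. Therefore
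\[
Z_N=\langle\Psi_0,\,G_m\T_{s_{m-1},s_m}\cdots\T_{s_1,s_2}G_1\Psi_0\rangle .
\]

This is a determinant of size $2n$. By $\det(1+XY)=\det(1+YX)$, as in the Eynard--Mehta formula, it equals $\det(1+[U_i\otimes\Pi_iK_{ij}])$, where $K_{ii}$ is the projection onto $k<0$. Write this matrix as $1+X+Y$, with $X$ the block diagonal part. Since $U_i^2=0$, we have $X^2=XY=0$. Hence $\det(1-X)=1$ and $(1-X)(1+X+Y)=1+Y$.
\end{proof}

Next take four rows $s_-<s<s'<s_+$. Call $(s_-,s_+)$ the \emph{outer} slab and $[s,s']$ the \emph{middle} slab. A \emph{strand} is a component of the intersection of a loop with the outer slab that meets the middle slab and is not a closed loop. It is a \emph{traversal} if it joins $s_-$ to $s_+$.

A strand cuts the outer slab in two. Let $\chi$ be the indicator of the part that does not contain the points far to the right. The strand contributes $\pm\chi$ to $\varphi$, according to its orientation. Reversing any set of strands produces another pair of configurations in the middle slab, of the same weight, possibly in another sector.

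Below row $s$, the nodes are joined in pairs by arcs. Call such an arc \emph{long} if it reaches $s_-$. Define long arcs above $s'$ in the same way, using $s_+$. Let $\mathcal A_L$ be the event that there are at most $L$ long arcs on each side. For a set $F$ of pairs of configurations in the middle slab, let $\T^F$ be $\T_{s,s'}$ with the partition functions restricted to $F$. Write $\|\T^F\|_f$ for its operator norm on sector $f$.

\begin{proposition}\label{reversal}
\emph{(a)} $\PP(\mathcal A_L,\ \text{at least $2k$ traversals})\le(2L^2)^ke^{-c(s'-s)k^2}$.

\emph{(b)} The probability that $\mathcal A_L$ occurs, and that reversing some set of at most two strands gives an element of $F$, is at most $36^L\max_{|f|\le2}\|\T^F\|_f$.
\end{proposition}

\begin{proof}
Let $\omega$ be an unoriented superposition below row $s$. Its weight $w(\omega)$ includes a factor $2$ for each closed loop. A \emph{marking} $\mathfrak m$ labels some long arcs $+$ or $-$. Let $v(\omega,\mathfrak m)$ be the sum of $e_{S^1}\otimes e_{S^2}$ over all assignments of the nodes in which
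\begin{itemize}
\item a $+$ arc has both ends in $S^1$, and a $-$ arc has both ends in $S^2$;
\item an unmarked arc has one end in each set.
\end{itemize}
Doubly occupied sites belong to both sets. Then $\sum_\omega w(\omega)v(\omega,\emptyset)=Z^-\Psi_0$ for some $Z^->0$.

The key inequality is
\begin{equation}\label{RP}
\langle v(\omega,\mathfrak m),v(\omega',\mathfrak m')\rangle\le\langle v(\omega,\emptyset),v(\omega',\emptyset)\rangle .
\end{equation}
Both sides vanish unless $\omega$ and $\omega'$ have the same nodes and the same doubly occupied sites. In that case their arcs form cycles. Each cycle has exactly two assignments without marks, and at most two with marks. This proves \eqref{RP}.

Let $\Phi^-=\sum w(\omega)v(\omega,\mathfrak m)$, summed over any family containing at most $R$ markings for each $\omega$. By \eqref{RP}, $\|\Phi^-\|\le RZ^-$. Similarly $\|\Phi^+\|\le RZ^+$ above row $s'$. With our normalization of $\T$, the full partition function is $Z^+Z^-$.

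Given a pair of samples in the event under study, choose the strands to reverse by any fixed rule. An arc that is not long lies within one strand or one closed loop, so it remains consistently oriented. Mark those long arcs whose two ends now point in the same direction. The result is a term of $\langle\Phi^+,\T^F\Phi^-\rangle$ with the weight of the original pair. This term determines the original pair, except for the orientations of the loops containing reversed strands.

For (a), half of the traversals point downwards; reverse $k$ of these. Each meets exactly one long arc on each side, and these arcs are distinct. So we obtain exactly $k$ marks $+$ on each side, and the sector is $k$. Here $R=L^k$. The ambiguous loops are the marked ones, so each term arises at most $2^k$ times. Now apply \eqref{gap}.

For (b), take $R=3^L$. Every ambiguous loop contains a long arc, so each term arises at most $4^L$ times. Only the sectors $|f|\le2$ occur.
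\end{proof}

\subsection{Analysis steps in the proof of Theorem \ref{main}}\label{analysis}

The \emph{lamination} of a loop collection relative to finitely many punctures is the homotopy class of the family of loops surrounding at least two of them. We use the following published results.

\begin{itemize}
\item[(F1)] Let $\rho$ be an $SL_2(\C)$ representation of the fundamental group of $\HH\setminus\{\Om_1,\dots,\Om_m\}$, unipotent around each puncture. Double it to the sphere by reflection. Let $A(w)$ be the coefficient of the Fuchsian system with this monodromy and with nilpotent residues at the points $p=\Om_j,\bar\Om_j$. The tau function $\mathfrak t(\rho)$ is defined by $\partial_p\log\mathfrak t=\frac12\operatorname{Res}_p\tr A^2$, and by $\mathfrak t\to1$ as the punctures tend to distinct real points. It is entire in $\rho$, and near the trivial representation it equals $\E\prod\frac12\tr\rho(\ell)$ for nested $\CLE$. See \cite{Db} and \cite[Theorem 1.3]{BC}.
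\item[(F2)] Suppose the functions $\E\prod\frac12\tr\rho(\ell)$ of a sequence of finite loop models converge to $\mathfrak t$, locally uniformly on these representations. Then the probability of each lamination converges to its $\CLE$ value. This is \cite[Theorem 1.4 and Corollary 1.7]{BC}; the hypothesis of that corollary is proved in \cite{BW}.
\end{itemize}

\begin{proposition}\label{laminations}
For $z_1,\dots,z_m\in\D$ on distinct rows, the lamination converges in law to that of $\Om^{-1}(\CLE)$.
\end{proposition}

\begin{proof}
Embed each $H_s$ in $\ell^2(\Z)$ through the $u_k^s$, and send the $k$th basis vector to $e^{ik\theta}\in L^2(d\theta/2\pi)$. The matrices $\Xi_{s_j}$ are uniformly bounded and converge strongly to multiplication by $b+2a\cos\theta$. This operator has no eigenvalues. Hence its spectral projection $\mathbf 1_{|\theta|<\theta(z_j)}$ is the strong limit of $\Pi_j$.

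By conditions 3 and 4, the entries of $K_{ij}$ converge and decay geometrically, uniformly in $N$. So $\Pi_iK_{ij}$ converges in trace norm. Put $w=e^{\tau(s_i)-i\theta}$ and $w'=e^{\tau(s_j)-i\theta'}$. Summing the geometric series, in both cases $i>j$ and $i<j$ the limit of $K_{ij}$ has kernel $e^{\tau(s_j)-\tau(s_i)}w/(w'-w)$ with respect to $d\theta'/2\pi$. Up to conjugation, this is
\[
\mathcal K(w,w')\,dw',\qquad\mathcal K(w,w')=\frac1{2\pi i(w'-w)}.
\]

Let $\Om_j=\Om(z_j)$. Let $\Gamma_j$ be the circular arc centred at $0$ that runs counterclockwise from $\bar\Om_j$ to $\Om_j$. By Proposition \ref{determinant}, $Z_N$ converges locally uniformly to an entire function $Z$ of the $U_j$. For small $U_j$ it has the cycle expansion
\begin{equation}\label{cycles}
\log Z=\sum_{r\ge2}\frac{(-1)^{r-1}}r\sum_{j_1,\dots,j_r}\tr(U_{j_1}\cdots U_{j_r})\int_{\Gamma_{j_1}}\!\!\cdots\!\int_{\Gamma_{j_r}}\prod_{l=1}^r\mathcal K(w_l,w_{l+1})\,dw_l,
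\end{equation}
where indices are cyclic and consecutive $j_l$ are distinct. By Lemma \ref{tau}, $Z=\mathfrak t$ for small $U_j$. Scaling the $U_j$ and continuing analytically gives $Z=\mathfrak t$ everywhere. Now apply (F2).
\end{proof}

Let $\mathsf n(s,s')$ be the number of traversals of the slab $(s,s')$.

\begin{proposition}\label{tight}
For each $\delta>0$ there are $c_\delta,C_\delta>0$ such that
\[
\PP(\mathsf n(s,s')\ge L)\le C_\delta e^{-c_\delta L^2}
\]
for all $N$ and $L$, whenever $s'-s\ge\delta$.
\end{proposition}

\begin{proof}
Since $\mathsf n\le CN$, we may assume that $N$ is large and that $L$ is large and even. Put $\delta_j=4^{-j}\delta$ and $L_j=8^jL$. Let $p_j$ be the maximum of $\PP(\mathsf n\ge L_j)$ over slabs of width at least $\delta_j$.

If $L_j>CN$, then $p_j=0$. Otherwise $\delta_j\ge c\delta N^{-2/3}$, so such a slab splits into three slabs of width at least $\delta_{j+1}$. Every long arc contains a traversal of one of the two outer parts. Hence Proposition \ref{reversal}(a) gives
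\[
p_j\le2p_{j+1}+(2L_{j+1}^2)^{L_j/2}e^{-c\delta_{j+1}L_j^2/4}.
\]
The quantity $\delta_{j+1}L_j=2^{j-2}\delta L$ dominates $\log L_{j+1}$, uniformly in $j$, once $L$ is large. So the last term is at most $\exp(-c\delta16^jL^2/32)$. Iterating,
\[
p_0\le\sum_{j\ge0}2^j\exp(-c\delta16^jL^2/32).\qedhere
\]
\end{proof}

An arc of diameter at least $\delta$ crosses one of a fixed finite family of slabs in the two directions. Hence
\begin{equation}\label{arcs}
\text{the maximal number of disjoint subarcs of diameter $\ge\delta$ is tight,}
\end{equation}
where the subarcs are taken from all the loops together.

\begin{lemma}\label{compact}
Let $\mathcal U_N$ be either the family of indicators of the interiors of the loops of diameter greater than $\delta$, or the family of functions $\chi$ of the strands for four fixed rows. In the second case restrict to a compact subset of the open middle slab. If $\kappa_\eps$ is a mollifier, then
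\[
\lim_{\eps\to0}\limsup_{N\to\infty}\E\sup_{\chi\in\mathcal U_N}\|\chi-\chi*\kappa_\eps\|_{L^1}=0 .
\]
\end{lemma}

\begin{proof}
Let $P_N(z,h)$ be the probability that some member of $\mathcal U_N$ differs at $z$ and $z+h$. By Fubini's theorem and bounded convergence, it suffices to show that $\limsup_NP_N(z,h)\to0$ as $h\to0$, for almost every $z$. We may take $z$ and $z+h$ on distinct rows.

Suppose $z\notin\bar\D$. By Lemma \ref{frozen}, with high probability no loop crosses the half-rows that lead from $z$ and $z+h$ away from $\D$. Then all the functions agree at the two points. Moreover no loop surrounds $z$.

Suppose $z\in\D$. The number of $\CLE$ loops surrounding both points tends to infinity as $h\to0$. Fix a small $\delta'>0$. By Proposition \ref{laminations} and \eqref{arcs}, with probability tending to one (first $N\to\infty$, then $h\to0$) some discrete loop of diameter less than $\delta'$ surrounds both points. Larger loops and strands are disjoint from its interior. In the second case this interior also lies in the outer slab. So all the functions agree at the two points.
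\end{proof}

We next show that two strands cannot run together. Fix four rows, and work in the coordinates $(\tau,\theta)$, with the inner product of $L^2(d\tau\,d\theta)$. Let $\zeta$ be smooth with compact support in the open middle slab. Let $(e_k)_{k\in\Z^2}$ be the real orthonormal Fourier basis of a large square containing this support. Define
\[
B_\Lambda(\chi,\chi')=\sum_k\min(|k|,\Lambda)\,\langle\chi,\zeta e_k\rangle\langle\chi',\zeta e_k\rangle .
\]

\begin{proposition}\label{mutual}
For each $\eps>0$,
\[
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\PP\big(|B_\Lambda(\chi_1,\chi_2)|>\eps\log\Lambda\ \text{for two distinct strands}\big)=0.
\]
\end{proposition}

\begin{proof}
Put $m_k=\min(|k|,\Lambda)$. By Lemma \ref{compact}, truncating $B_\Lambda$ to $|k|\le\Lambda'$ causes an error that tends to zero in probability, uniformly over the strands, as $N\to\infty$ and then $\Lambda'\to\infty$. So it suffices to treat the truncated form $B$, with bounds independent of $\Lambda'$.

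Let $\mathfrak h_f$ be the Gaussian field of Lemma \ref{gauss}. Let $v_k$ be the variance of $\langle\mathfrak h_f,\zeta e_k\rangle$, which does not depend on $f$. Set
\[
W(\varphi)=B(\varphi,\varphi)-\sum_{|k|\le\Lambda'}m_kv_k .
\]
For $g\in H_0^1(\R\times(0,\pi))$ extended by zero, the Poincar\'e inequality gives $\|\zeta g\|_{H^1}\le C\|\nabla g\|_2$. By duality, the covariance matrix of the $\langle\mathfrak h_f,\zeta e_k\rangle$ is at most $C\operatorname{diag}((1+|k|^2)^{-1})$ as a quadratic form. The mean of $\mathfrak h_f$ is Lipschitz, so its product with $\zeta$ lies in $H^1$. Wick's formula then gives, for $|f|\le2$,
\[
\E\,W(\mathfrak h_f)^2\le C+C\sum_k\frac{m_k^2}{(1+|k|^2)^2}\le C\log\Lambda .
\]

Replace the finitely many functions $\zeta e_k$ by sufficiently close $L^2$ approximations from the dense class in Lemma \ref{gauss}. This preserves the last bound, and it changes $B$ by an arbitrarily small amount on bounded functions. The event $F=\{|W(\varphi)|\ge\eps\log\Lambda\}$ then satisfies
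\[
\limsup_N\PP_f(F)\le C/(\eps^2\log\Lambda).
\]

The four orientations of two strands give fields $\varphi_0+\sigma_1\chi_1+\sigma_2\chi_2$ with $\sigma_1,\sigma_2=\pm1$, and
\[
\sum_{\sigma_1,\sigma_2}\sigma_1\sigma_2\,W(\varphi_0+\sigma_1\chi_1+\sigma_2\chi_2)=8B(\chi_1,\chi_2).
\]
So if $|B(\chi_1,\chi_2)|>\frac\eps2\log\Lambda$, one of the four lies in $F$. By Proposition \ref{reversal}(b) and Lemma \ref{gauss}(b), for every $\eta>0$ the upper limit of the probability of this is at most
\[
\limsup_N\PP(\mathcal A_L^c)+36^L\big(\eta+C_\eta\,\eps^{-1}(\log\Lambda)^{-1/2}\big).
\]
Let $\Lambda\to\infty$, then $\eta\to0$, and finally $L\to\infty$, using Proposition \ref{tight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
List the loops $\ell_{N,1},\ell_{N,2},\dots$ by decreasing diameter, completing the list with constant curves. Let $D_{N,i}$ be their interiors. By \eqref{arcs}, the loops can be parametrized so that each is tight in the uniform topology \cite{AB}. By Lemma \ref{compact}, each $\mathbf 1_{D_{N,i}}$ is tight in $L^1$.

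Pass to a subsequence and use Skorokhod's theorem. Then, almost surely, $\ell_{N,i}\to\ell_i$ uniformly and $\mathbf 1_{D_{N,i}}\to\mathbf 1_{D_i}$ in $L^1$ for each $i$. Also $\operatorname{diam}\ell_i\to0$ as $i\to\infty$. By Lemma \ref{frozen}, $D_i\subset\D$ up to null sets.

\emph{Step 1: the interiors.} Sample independent uniform points $z_1,z_2,\dots$ of $\D$. For each $m$, record with multiplicity the sets $\{a\le m:z_a\in D_i\}$ having at least two elements. Loops of small diameter cannot contribute such a set. So by Proposition \ref{laminations}, these records have the same joint law with the $z_a$ as the records for $\Om^{-1}(\CLE)$.

By the law of large numbers, the points and the records determine the collection of those $D_i$ that have positive area. This collection therefore has the law of the interiors of $\Om^{-1}(\CLE)$, each occurring once. We take these $D_i$ to be Jordan domains, whose boundaries have zero area, and we take the other $D_i$ to be empty.

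It remains to prove that every nonconstant $\ell_i$ is a parametrization of $\partial D_i$. Use both directions, rational rows, and a countable family of cutoffs containing one for each pair of nested rational rectangles. By Proposition \ref{mutual} and Fatou's lemma, almost surely, for all these choices,
\begin{equation}\label{small}
\liminf_{\Lambda\to\infty}\ \liminf_{N\to\infty}\ \frac{1}{\log\Lambda}\max_{\text{distinct strands}}|B_\Lambda(\chi_1,\chi_2)|=0 .
\end{equation}
Below we write $\ell,\ell_N,D,D_N$ without the index $i$.

\emph{Step 2: $\ell$ lies in $\partial D$.} Suppose not. Then $\ell$ is nonconstant on a time interval during which it avoids $\partial D$. In one of the two directions, the coordinate $s$ is nonconstant on this interval. Shorten the interval so that $s$ is still nonconstant and the path lies inside a $(\tau,\theta)$-rectangle $Q'$ whose closure misses $\partial D$.

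Choose the four rows strictly within the range of $s$ on this interval. For large $N$, this part of $\ell_N$ contains a traversal, with function $\chi_1$. Choose a rectangle $Q\subset Q'$ in the middle slab that extends beyond the path on both sides in the $\theta$ direction. Choose $\zeta$ equal to $1$ on $Q$ and supported in $Q'$. The function $\chi_1$ equals $1$ near one side of $Q$ and $0$ near the opposite side. By Lemma \ref{jump},
\begin{equation}\label{large}
B_\Lambda(\chi_1,\chi_1)\ge c\log\Lambda
\end{equation}
for large $\Lambda$ and $N$.

On the middle slab, $\mathbf 1_{D_N}=\sum_j\pm\chi_j$, summed over the strands of $\ell_N$. Their number stays bounded, since $\ell_N$ converges uniformly. On $Q'$, the function $\mathbf 1_{D_N}$ converges in $L^2$ to a constant. Also $|B_\Lambda(\chi_1,1)|\le C\|\zeta\|_{H^1}$. Thus for fixed $\Lambda$, as $N\to\infty$,
\[
B_\Lambda(\chi_1,\chi_1)\le\sum_{j\ne1}|B_\Lambda(\chi_1,\chi_j)|+C+o(1).
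\]
With \eqref{large}, this contradicts \eqref{small}. In particular, $D$ is not empty.

\emph{Step 3: $\ell$ does not backtrack.} The loops $\ell_N$ are simple and $\mathbf 1_{D_N}\to\mathbf 1_D$. So $\ell$ winds once around the points of $D$, and it has degree $\pm1$ as a map to $\partial D$.

Suppose this map is not weakly monotone. Then there are an arc $\sigma\subset\partial D$ and two disjoint time intervals, on each of which $\ell$ passes from one end of $\sigma$ to the other while staying in $\sigma$. After choosing the direction and shortening $\sigma$, we may assume that $\sigma$ joins two levels $r<r'$ and otherwise lies strictly between them.

Choose a middle slab $[s,s']\subset(r,r')$. Then choose $s_-\in(r,s)$ and $s_+\in(s',r')$ so that $\sigma$ stays in $(s_-,s_+)$ between its first and last visits to the middle slab. For large $N$, each of the two time intervals contains a traversal of $\ell_N$. Let $\chi_1,\chi_2$ be their functions.

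Each traversal is uniformly close to a path in $\sigma$ that joins the part of $\sigma$ before the first visit to the part after the last visit. Let $z\notin\sigma$ lie in the open middle slab. The value $\chi_j(z)$ is the absolute value of the signed number of crossings of the half-row to the right of $z$. By homotopy invariance, for large $N$ this number is the same for both traversals as for $\sigma$. Since $\sigma$ has zero area, $\chi_1-\chi_2\to0$ in $L^2$ on compact subsets of the middle slab.

Take $Q$ wider than the domain and $\zeta=1$ on $Q$. Then \eqref{large} holds, and $B_\Lambda(\chi_1,\chi_2)=B_\Lambda(\chi_1,\chi_1)+o(1)$. This again contradicts \eqref{small}.

So every nonconstant $\ell_i$ is a weakly monotone parametrization of $\partial D_i$. By Step 1, every subsequential limit is $\Om^{-1}(\CLE)$.
\end{proof}

\section{Specific Results}\label{specific}
\subsection{Paths in a hexagon}

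Theorem \ref{hexagon} follows from Theorem \ref{main} and the next statement.

\begin{theorem}\label{isnormal}
The hexagon with weight $e^{\mu\mathrm{Vol}/N}$ is normal in all three directions.
\end{theorem}

The measure is symmetric under permutations of the axes of the box, so it suffices to treat one direction. Set
\[
j_1=\tfrac12(A+B-1),\qquad j_2=\tfrac12(A+C-1),\qquad J_0=\tfrac12(B+C).
\]
The sites are the pairs $(m_1,m_2)$ with $m_i\in\{-j_i,-j_i+1,\dots,j_i\}$ and $|M|\le J_0$, where $M=m_1+m_2$. The coordinates are $x=m_1/N$ and $s=M/N$. The first and last rows have $n=A$ sites. Each step of a path increases $m_1$ or $m_2$ by one.

\subsection{Algebraic steps in the proof of Theorem \ref{isnormal}}

The diagonalization below is due to \cite{G} for $\mu=0$ and to \cite{BGR} in general. We express it through Clebsch--Gordan coefficients. Put $q=e^{\mu/2N}$ and $[l]=(q^l-q^{-l})/(q-q^{-1})$, with $[l]=l$ if $\mu=0$.

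The sites index a basis of the tensor product of the representations of $U_q(\mathfrak{sl}_2)$ of spins $j_1$ and $j_2$. As the step matrix, take the raising operator
\[
t=\mathsf E_1q^{m_2}+q^{-m_1}\mathsf E_2,\qquad \mathsf E_i|m_i\rangle=\sqrt{[j_i-m_i][j_i+m_i+1]}\,|m_i+1\rangle .
\]
The product of the square roots along a path depends only on its endpoints. Flipping a corner of a path multiplies the remaining weight by $q^{\pm2}$. So $t$ defines the required measure.

Row $M$ has the orthonormal basis $|J,M\rangle$ with $\max(|M|,|j_1-j_2|)\le J\le j_1+j_2$, and
\[
t\,|J,M\rangle=\sqrt{[J-M][J+M+1]}\,|J,M+1\rangle .
\]
Put $u_k=|J,M\rangle$ with $k=J_0-1-J$. The smallest index is $-A$. The corresponding vector is positive, because it is obtained by applying $t$ repeatedly to $|{-j_1},-j_2\rangle$.

Take $\xi(x)=(e^{\mu x}-1)/\mu=(q^{2m_1}-1)/\mu$, with $\xi(x)=x$ if $\mu=0$. The coefficients of $|J,M\rangle$ are $q$-Hahn polynomials \cite{KK}. Their three-term recurrence \cite[Section 14.6]{KLS} says that $q^{2m_1}$ is tridiagonal in $J$. With the usual choice of signs, its entry between $J$ and $J-1$ is $(q-q^{-1})q^M$ times
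\[
\frac{\sqrt{[J-M][J+M][J+j_1-j_2][J-j_1+j_2][j_1+j_2+1+J][j_1+j_2+1-J]}}{[2J]\sqrt{[2J-1][2J+1]}} .
\]
With $C_j=q^{2j+1}+q^{-2j-1}$, its diagonal entry is
\[
\frac{C_J(C_{j_1}q^{2M}+C_{j_2})-C_0(C_{j_1}+C_{j_2}q^{2M})}{C_J^2-C_0^2}.
\]
For $\mu=0$, the entries of $\xi$ are the limits of the resulting expressions as $\mu\to0$. This proves condition 1.

Since $[l]/l$ is nondecreasing,
\[
\frac{c_{k+1}^2}{c_k^2}=\frac{[J-M-1][J+M]}{[J-M][J+M+1]}\le\frac{J+M}{J+M+1}\le e^{-2c/N}
\]
whenever $c_{k+1}>0$. This proves condition 3.

\subsection{Analysis steps in the proof of Theorem \ref{isnormal}}

Write $\{y\}=\frac2\mu\sinh\frac{\mu y}2$, so that $[Ny]/N\to\{y\}$. Put
\[
\lambda=\tfrac12(\beta+\gamma),\qquad\iota_1=\tfrac12(\alpha+\beta),\qquad\iota_2=\tfrac12(\alpha+\gamma).
\]
For $|k|\le\sqrt N$ we have $J/N\to\lambda$ uniformly. Substituting in the formulas above gives conditions 2 and 4 on $(-\lambda,\lambda)$, with
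\begin{gather*}
\tau(s)=\frac12\log\frac{\{\lambda+s\}}{\{\lambda-s\}},\\
a(s)=\frac{e^{\mu s/2}\sqrt{\{\lambda-s\}\{\lambda+s\}\{\alpha\}\{\beta\}\{\gamma\}\{\alpha+\beta+\gamma\}}}{\{2\lambda\}^2},\\
1+\mu b(s)=\frac{\cosh\mu\lambda\,(e^{\mu s}\cosh\mu\iota_1+\cosh\mu\iota_2)-\cosh\mu\iota_1-e^{\mu s}\cosh\mu\iota_2}{\sinh^2\mu\lambda}.
\end{gather*}
This completes the proof of Theorem \ref{isnormal}. Together with \eqref{Omega}, these formulas define $\D$ and $\Om$.

For $\mu=0$, put $y=s/\lambda$. Then $b=Py$ and $2a=Q\sqrt{1-y^2}$, where
\[
P=\frac{\lambda^2+\iota_1^2-\iota_2^2}{2\lambda},\qquad Q=\frac{\sqrt{\alpha\beta\gamma(\alpha+\beta+\gamma)}}{2\lambda}.
\]
Heron's formula gives $P^2+Q^2=\iota_1^2$. So $\D$ is an ellipse tangent to the sides $x=\pm\iota_1$. By symmetry it is tangent to the sides $s-x=\pm\iota_2$, and it is also tangent to $s=\pm\lambda$. In the coordinates $((x-Py)/Q,\,y)$, formula \eqref{Omega} becomes \eqref{klein}.

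\section{Asymptotic Lemmas}\label{lemmas}
\subsection{Frozen and Gaussian limits}

\begin{lemma}\label{frozen}
Fix $\eps>0$ and a compact subinterval of $(s_{\min},s_{\max})$. With probability tending to one, no row in this interval has a node with $|\xi(x)-b(s)|\ge2a(s)+\eps$.
\end{lemma}

\begin{proof}
The occupied set of a row is determinantal, with kernel the projection $P$ onto the $u_k$ with $k<0$. So $x$ is a node with probability $2P_{xx}(1-P_{xx})=2\sum_{y\ne x}P_{xy}^2$. By tridiagonality, $(\xi(x)-\xi(y))P_{xy}$ is a bounded multiple of $u_0(x)u_{-1}(y)-u_{-1}(x)u_0(y)$. The probability is therefore at most $CN^2(u_0(x)^2+u_{-1}(x)^2)$.

Let $d=\lfloor\sqrt N\rfloor-2$ and $k\in\{-1,0\}$. By condition 2,
\[
(2a+\eps)^d\,|u_k(x)|\le\|(\Xi-b)^du_k\|\le(2a+\eps/2)^d .
\]
So the probability is $O(e^{-c\sqrt N})$. Sum over the $O(N^2)$ sites.
\end{proof}

Let $\PP_f$ be the law of a pair of configurations in an interior slab, with boundary weights $\Psi_f$ on both rows. Since $\T\Psi_f$ is a multiple of $\Psi_f$, these laws are consistent under restriction to smaller slabs.

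Let $\mathfrak h_f$ be the Gaussian field on $\R^2$ with mean $\frac{2f}\pi\min(\max(\theta,0),\pi)$ and with covariance
\[
\frac2{\pi^2}\sum_{l\ge1}\frac{\sin l\theta\,\sin l\theta'}{l}\,e^{-l|\tau-\tau'|}
\]
for $\theta,\theta'\in(0,\pi)$, and zero otherwise. This covariance is $2/\pi$ times the Dirichlet Green function of the strip.

\begin{lemma}\label{gauss}
Fix $f$, interior rows $s<r<r'<s'$, and a large $R$.

\emph{(a)} There is a dense class of test functions in $L^2(d\tau\,d\theta)$, on the region $[-R,R]\times[r,r']$ of the $(x,s)$ plane, against which $\varphi$ converges under $\PP_f$ to $\mathfrak h_f$, jointly and with all moments.

\emph{(b)} For each $\eta>0$ there is $C_\eta$ such that, for large $N$ and all events $F$ depending only on the slab $[r,r']$,
\[
\|\T^F_{s,s'}\|_f\le\eta+C_\eta\,\PP_f(F)^{1/2}.
\]
\end{lemma}

\begin{proof}
(a) For a polynomial $p$, let $X_p$ be the sum of $p(\xi(x))$ over the occupied sites of one copy on one row, minus its mean in the state $\psi_0$. On wedges, $X_p$ acts as the normally ordered second quantization of $p(\Xi)$. It changes the energy by at most $\deg p$.

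By condition 2, its matrix entries between states of bounded energy converge to those of $\sum_l\hat p_l\,\mathsf a_l$. Here $\hat p_l$ are the Fourier coefficients of $p(b+2a\cos\theta)$, and the $\mathsf a_l$ are the Heisenberg operators of the boson--fermion correspondence \cite{KR}. They satisfy $[\mathsf a_l,\mathsf a_{l'}]=l\delta_{l,-l'}$, the operator $\mathsf a_l$ lowers the energy by $l$, and $\mathsf a_0\psi_f=f\psi_f$.

A mixed moment of the $X_p$ is a matrix element of a product of such operators and of operators $\T$. Only finitely many states contribute. By \eqref{gap}, the moments converge, uniformly in the rows, to those of a Gaussian family. The two copies are independent and have means $\pm f\hat p_0$. The covariance within a copy is $\sum_{l\ge1}l\,\hat p_l\hat p'_l\,e^{-l|\tau-\tau'|}$.

If $p(\xi(-R))=0$, then $\int_{-R}^R\varphi\,\partial_xp(\xi(x))\,dx$ is the difference of the $X_p$ of the two copies. Integrating by parts in $\theta$ identifies the limit with $\mathfrak h_f$. Now integrate over the rows against a continuous function of $s$. Linear combinations of the resulting test functions are dense, because polynomials are dense and $|\partial x/\partial\theta|$ is bounded and almost everywhere positive.

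(b) We have $\T^F_{s,s'}=\T_{r',s'}\T^F_{r,r'}\T_{s,r}$. The middle factor has norm at most $1$, since its entries lie between $0$ and those of $\T_{r,r'}$. By \eqref{gap}, at the cost of an error $\eta$ it suffices to bound $\langle v',\T^F_{r,r'}v\rangle$ for unit vectors $v,v'$ of energy at most some $d=d(\eta)$.

Let $X_l$ correspond to the polynomial with $p(b+2a\cos\theta)=2\cos l\theta$, and give it degree $l$. Apply to $\Psi_f$ the monomials of degree at most $d-f^2$ in the $X_l$ of both copies. The resulting vectors have energy at most $d$. In the limit $X_l=\mathsf a_l+\mathsf a_{-l}$, and the vectors form a basis of this finite-dimensional space, by the boson--fermion correspondence.

Hence for large $N$ we can write $v=V\Psi_f$ and $v'=V'\Psi_f$, where $V,V'$ are polynomials in the $X_l$ with bounded degrees and coefficients. Their fourth moments under $\PP_f$ are bounded, by the proof of (a). The eigenvalue of $\Psi_f$ is at most $1$. Thus, by H\"older's inequality,
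\[
|\langle v',\T^F_{r,r'}v\rangle|\le\E_f|V'\mathbf 1_FV|\le C_\eta\,\PP_f(F)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Jumps and cycles}

\begin{lemma}\label{jump}
Let $Q$ be a $(\tau,\theta)$-rectangle on which $\zeta=1$. Suppose $\chi$ takes values in $\{0,1\}$, equals $1$ within distance $h_0$ of one side $\theta=\text{const}$ of $Q$, and equals $0$ within distance $h_0$ of the opposite side. Then $B_\Lambda(\chi,\chi)\ge c\log(h_0\Lambda)$, with $c$ independent of $\chi$.
\end{lemma}

\begin{proof}
Let $g=\zeta\chi$, and let $g_h$ be its translate by $h<h_0$ in the $\theta$ direction. On each line $\tau=\text{const}$ in $Q$, telescoping gives $\int|\chi(\theta+h)-\chi(\theta)|\,d\theta\ge h$. Since the integrand is $0$ or $1$, we get $\|g_h-g\|_2^2\ge ch$. By Parseval's identity,
\[
c\log(h_0\Lambda)\le\int_{1/\Lambda}^{h_0}\frac{\|g_h-g\|_2^2}{h^2}\,dh\le C\sum_k\langle g,e_k\rangle^2\int_{1/\Lambda}^\infty\frac{\min(1,|k|^2h^2)}{h^2}\,dh .
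\]
The last integral is at most $2\min(|k|,\Lambda)$.
\end{proof}

The final lemma is a version of the classical relation between tau functions and Cauchy kernels; compare \cite[Section 2.2]{Db}.

\begin{lemma}\label{tau}
For small $U_j$, the function $Z$ in \eqref{cycles} equals $\mathfrak t(\rho)$.
\end{lemma}

\begin{proof}
Define
\[
\mathcal R(w,w')=\mathcal K(w,w')+\sum_{r\ge1}(-1)^r\sum_{j_1,\dots,j_r}U_{j_1}\cdots U_{j_r}\int\mathcal K(w,w_1)\cdots\mathcal K(w_r,w')\,dw_1\cdots dw_r,
\]
where $w_l\in\Gamma_{j_l}$ and consecutive $j_l$ are distinct. The arcs are disjoint, so the series converges for small $U_j$.

Since $U_j^2=0$, the product $U_j\mathcal R$ contains no term beginning with $\Gamma_j$. The Plemelj formula therefore gives $\mathcal R_{\rm out}=(1+U_j)\mathcal R_{\rm in}$ as $w$ crosses $\Gamma_j$, with at most logarithmic growth at the endpoints. The function $Y(w)=\lim_{w'\to\infty}\mathcal R/\mathcal K$ has the same jumps and growth, and $Y(\infty)=1$. By Liouville's theorem, $\det Y=1$ and
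\[
\mathcal R(w,w')=\mathcal K(w,w')\,Y(w)Y(w')^{-1}.
\]

Near an endpoint $p$ of $\Gamma_j$,
\[
Y=\Big(1\mp\frac{U_j}{2\pi i}\log(w-p)\Big)\hat Y,
\]
where $\hat Y$ is holomorphic and invertible. The upper sign is for $p=\Om_j$ and the lower for $p=\bar\Om_j$. Thus $Y^{-1}$ solves the Fuchsian system in (F1), with
\[
A=-Y^{-1}Y'=\pm\frac{\hat Y^{-1}U_j\hat Y}{2\pi i(w-p)}-\hat Y^{-1}\hat Y' .
\]
It follows that $\frac12\operatorname{Res}_p\tr A^2=\mp\frac1{2\pi i}\tr(U_j\hat Y'\hat Y^{-1})(p)$.

On the other hand, differentiating \eqref{cycles} with respect to $p$ fixes one integration variable at $p$ and cancels the factor $1/r$. This gives
\[
\partial_p\log Z=\pm\lim_{w,w'\to p}\tr\big(U_j(\mathcal R-\mathcal K)(w,w')\big)=\mp\frac1{2\pi i}\tr(U_j\hat Y'\hat Y^{-1})(p).
\]
So $Z$ and $\mathfrak t$ have the same logarithmic derivatives. Both tend to $1$ when the arcs shrink to distinct points of the real axis.
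\end{proof}

\end{document}
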